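\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Ll}{\mathcal L}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\tL}{\widetilde\Lambda}

\newtheorem{teo}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Assumption}{A}

\begin{document}

\title{Stochastic homogenization of Hamilton-Jacobi equations in the nonconvex case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove homogenization for coercive Hamilton-Jacobi equations, of first order or with a degenerate random diffusion, in media generated by independent and identically distributed variables. The dimension is arbitrary, and no convexity or other condition on the shape of the Hamiltonian is imposed. We require that the coefficients depend continuously on the variables and that the common law have compact connected support. For monotone Bernoulli and Poisson media, we prove homogenization for all but countably many values of the parameter. The nonlinear adjoint method bounds the total influence of the variables on the solution, and hypercontractivity turns this bound into concentration. A renormalization argument then shows that the approximate effective Hamiltonians can drift only where they are flat. Together with coercivity, this forces them to converge.
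\end{abstract}

\section{Introduction}

The theory of homogenization describes the large-scale behavior of equations with rapidly oscillating coefficients. For Hamilton-Jacobi equations it began with the work of Lions, Papanicolaou and Varadhan \cite{LPV} on periodic media. In stationary ergodic media, convex Hamiltonians were treated in \cite{Sou}, \cite{RT}, and the corresponding viscous equations in \cite{LS}, \cite{KRV}. Many authors have since worked to remove convexity. Their results cover level-set convex Hamiltonians \cite{AS}, one-dimensional problems \cite{ATY1}, \cite{Gao}, \cite{DKY}, Hamiltonians built from quasiconvex pieces \cite{ATY2}, \cite{QTY}, and certain isotropic media \cite{CS}.

The problem considered here is
\begin{equation}\label{hje}
\begin{cases}
u^\ep_t-\ep\tr\big(A(\tfrac x\ep,\omega)D^2u^\ep\big)+H(\tfrac x\ep,Du^\ep,\omega)=0&\text{in }\Rr^d\times(0,\infty),\\
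u^\ep(x,0)=g(x),
\end{cases}
\end{equation}
where $A=\sigma\sigma^\top$ may degenerate or vanish. We say that \eqref{hje} \emph{homogenizes} if there is a deterministic, locally Lipschitz, coercive function $\overline H$ with the following property. Almost surely, for every uniformly continuous $g$, the functions $u^\ep$ converge locally uniformly, as $\ep\to0$, to the solution of
\begin{equation}\label{eff}
\bar u_t+\overline H(D\bar u)=0,\qquad \bar u(x,0)=g(x).
\end{equation}
An example covered by the assumptions of Section \ref{ma} is
\[
H(x,p,\omega)=H_0(p)+\sum_{z\in\Zz^d}\omega_z\,V(x-z),
\]
where $V$ is Lipschitz with compact support and the $\omega_z$ are independent and uniform on $[0,1]$. If $\sigma=0$, then $H_0$ can be any locally Lipschitz coercive function. Otherwise it should grow like $|p|^\gamma$ for some $\gamma>1$.

Without convexity, ergodicity does not imply homogenization. Ziliotto \cite{Zil} gave a counterexample in dimension two, which was extended to Hamiltonians with a strict saddle point in \cite{FS} and to viscous equations in \cite{FFZ}. The media in these examples have long-range correlations. This leaves the question of whether independence restores homogenization. Under a finite range of dependence, the answer is known to be positive for positively homogeneous Hamiltonians \cite{AC}, for Hamiltonians with strictly star-shaped sublevel sets \cite{FS}, and for differential games whose dynamics advance in a fixed direction \cite{DSZ}. Each of these results relies on the geometry of $H$. As far as we know, the question has remained open for general coercive Hamiltonians when $d\geq2$, even in the example above.

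Our main result answers it for a large class of media. The variables $\omega_z$ take values in a compact metric space $K$, which is the support of their law.

\begin{teo}\label{main}
Assume A\ref{a1}-A\ref{a3} from Section \ref{ma}, and suppose that $K$ is connected. Then \eqref{hje} homogenizes.
\end{teo}

For two-phase media we obtain the following.

\begin{teo}\label{bern}
Assume A\ref{a1}-A\ref{a3} with $K=\{0,1\}$ and $\Pp(\omega_z=1)=\theta$. Suppose that $\sigma$ does not depend on $\omega$ and that $H$ is nondecreasing in each $\omega_z$. Then \eqref{hje} homogenizes for all $\theta\in(0,1)$ outside a countable set.
\end{teo}

\begin{Corollary}\label{pois}
Let $\sigma$ be constant and, for $\Pi\subset\Rr^d$, let
\[
H(x,p,\Pi)=H_0\big(p,\min\{1,\operatorname{dist}(x,\Pi)\}\big),
\]
where $H_0$ is continuous and either nondecreasing or nonincreasing in its second variable. Suppose that A\ref{a2}-A\ref{a3} hold uniformly in $\Pi$. If $\Pi$ is a Poisson point process, then \eqref{hje} homogenizes for all intensities outside a countable set.
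\end{Corollary}

We do not decide what happens at the exceptional parameters, nor for an arbitrary medium with finite range of dependence. We also obtain no rate of convergence. In these respects our theorems complement \cite{AC}, \cite{FS}, \cite{DSZ} and do not contain them.

The starting point is the nonlinear adjoint method of Evans \cite{Ev}. Gomes, Pimentel and S\'anchez-Morgado \cite{GPS} used it for superquadratic mean-field games. They write the response of the solution to a source term as an integral against the adjoint density issued from a Dirac mass, and they control this integral by weighted estimates that come from the equation itself. See \cite{CG}, \cite{Cir} for later developments in regularity theory. Here the source term is a variation of the medium. The method shows that the influences of all the sites have a bounded sum, and this does not require convexity. The weighted Hessian bound that we use for degenerate diffusions goes back to \cite{CGMT}. Related continuous dependence estimates are proved by doubling variables in \cite{JK}.

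To pass from influences to concentration we use the averaging device of Benjamini, Kalai and Schramm \cite{BKS} and a form of Talagrand's inequality \cite{Tal}. See \cite{BR} for tail bounds in first-passage percolation, \cite{MN} for convex Hamilton-Jacobi equations, and \cite{FK} for sharp thresholds. Concentration does not by itself give homogenization, since the mean could oscillate as the scale grows and no subadditive quantity is available. The main new step, in Section \ref{ren}, excludes this. It is a recursion that tolerates one bad box at each scale, as in multiscale analysis \cite{vDK}. We cross the bad box by bending a plane to a slope for which that box is harmless.

The assumptions are listed in Section \ref{ass}. Section \ref{outline} states the intermediate results and deduces the theorems from them.

\section{Assumptions and outline of the proof}\label{ma}

We first describe the media and the coefficients. We then reduce the main results to five statements, which are proved in the later Sections.

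\subsection{Assumptions}\label{ass}

We write $Q_r(x)=x+[-r,r]^d$ and $Q_r=Q_r(0)$. Matrices carry the Euclidean norm. For $y\in\Zz^d$ we set $(\tau_y\omega)_z=\omega_{z+y}$.

\begin{Assumption}\label{a1}
$K$ is a compact metric space, $\mu$ is a Borel probability measure with support $K$, and $\Omega=K^{\Zz^d}$ carries the product topology and the measure $\Pp=\mu^{\otimes\Zz^d}$. The functions $\sigma:\Rr^d\times\Omega\to\Rr^{d\times d'}$ and $H:\Rr^d\times\Rr^d\times\Omega\to\Rr$ are continuous, and for $y\in\Zz^d$
\begin{equation}\label{stat}
\sigma(x+y,\omega)=\sigma(x,\tau_y\omega),\qquad H(x+y,p,\omega)=H(x,p,\tau_y\omega).
\end{equation}
\end{Assumption}

The range of dependence need not be finite. In the next two Assumptions the constants are independent of $\omega$, which we omit.

\begin{Assumption}\label{a2}
The matrix $\sigma$ is bounded by $C_0$ and is $C_0$-Lipschitz in $x$. For every $R$ there is $C_R$ such that, on $\{|p|\leq R\}$, $H$ is bounded by $C_R$ and is $C_R$-Lipschitz in $(x,p)$.
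\end{Assumption}

\begin{Assumption}\label{a3}
One of the following holds.
\begin{enumerate}
\item[(i)] $\sigma\equiv0$, and $H(x,p)\to+\infty$ as $|p|\to\infty$, uniformly in $x$ and $\omega$.
\item[(ii)] For some $\gamma>1$,
\begin{gather*}
C_0^{-1}|p|^\gamma-C_0\leq H(x,p)\leq C_0(1+|p|^\gamma),\\
|H(x,p)-H(y,p)|\leq C_0(1+|p|^\gamma)|x-y|.
\end{gather*}
\end{enumerate}
\end{Assumption}

A family of pairs $(\sigma,H)$ is \emph{uniform} if its members satisfy A\ref{a2} and the same case of A\ref{a3}, with common bounds. A \emph{medium} is a random pair whose realizations form a uniform family and whose law is invariant under integer translations.

Solutions are understood in the viscosity sense. If $Dg$ and $D^2g$ are bounded, then \eqref{hje} has a unique Lipschitz solution, see Lemma \ref{lip}. By the comparison principle, the solution map is nonexpansive for the uniform distance. It therefore extends by continuity to uniformly continuous data, and this defines $u^\ep$ in general. The same applies to \eqref{eff}.

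\subsection{Outline of the proof}\label{outline}

We work with the unscaled equation
\begin{equation}\label{hj}
u_t-\tr(A(x)D^2u)+H(x,Du)=0.
\end{equation}
Let $u_q$ be its solution with initial data $q\cdot x$, and define
\[
\Lam_T(q,x)=\frac{q\cdot x-u_q(x,T)}{T}.
\]
A function of $T$ is \emph{negligible} if it is $O((\log T)^{-N})$ as $T\to\infty$, for every $N$. A medium \emph{concentrates at $q$} if there is a number $\overline H(q)$ such that
\[
\Pp\big(|\Lam_T(q,0)-\overline H(q)|>\de\big)
\]
is negligible for every $\de>0$. This is the property we need to establish.

\begin{Proposition}\label{affine}
If a medium concentrates at every $q\in\mathbb Q^d$, then \eqref{hje} homogenizes.
\end{Proposition}

The adjoint method gives an estimate on the dependence of $\Lam_T$ on the coefficients that is uniform in time.

\begin{teo}\label{stab}
Let $(\sigma^0,H^0)$ and $(\sigma^1,H^1)$ belong to a uniform family, and let $|q|\leq B$. There are $C$ and $R$, depending only on $B$ and the family, such that for all $T\geq1$ and $x\in\Rr^d$
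\[
|\Lam^1_T(q,x)-\Lam^0_T(q,x)|\leq C\Big(\sup|\sigma^1-\sigma^0|+\sup_{\Rr^d\times\{|p|\leq R\}}|H^1-H^0|\Big).
\]
\end{teo}

We say that the media $(\sigma^k,H^k)$ \emph{approximate} $(\sigma,H)$ if two conditions hold. First, all their realizations belong to one uniform family. Second, each of them can be coupled with $(\sigma,H)$ so that, for every $R$, the quantity $\sup|\sigma^k-\sigma|+\sup_{|p|\leq R}|H^k-H|$ has a deterministic bound that tends to zero.

Concentration at $q$ passes to the limit under approximation. Indeed, Theorem \ref{stab} gives $|\Lam_T^k-\Lam_T|\leq e_k$ with $e_k\to0$. Hence
\[
\limsup_{T\to\infty}\big|\Ee\Lam_T(q,0)-\overline H{}^k(q)\big|\leq e_k.
\]
So $\overline H{}^k(q)$ has a limit $\overline H(q)$, and $|\Lam_T-\overline H|>\de$ implies $|\Lam^k_T-\overline H{}^k|>\de/2$ for a fixed large $k$.

Let $E=\Rr$ or $E=\{0,1\}$. Coefficients indexed by $\omega\in E^{\Zz^d}$ are called \emph{local} if
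\begin{itemize}
\item they form a uniform family and satisfy \eqref{stat};
\item for some $r$, their values at $x$ depend only on the $\omega_z$ with $z\in Q_r(x)$;
\item they are Lipschitz in $\omega$ for the supremum norm, uniformly for $x\in\Rr^d$ and bounded $p$.
\end{itemize}

\begin{Lemma}\label{red}
A medium as in Theorem \ref{main} is approximated by media with local coefficients and independent standard Gaussian variables. A medium as in Theorem \ref{bern} is approximated by media with local coefficients that do not depend on $\theta$ and satisfy the hypotheses of that theorem.
\end{Lemma}

Now fix local coefficients and a slope $p_0$. By coercivity we can choose $p_1$ with
\begin{equation}\label{gap}
\inf_{x,\omega}H(x,p_1,\omega)\geq\sup_{x,\omega}H(x,p_0,\omega)+1.
\end{equation}
Let $\Gamma_*$ be the segment $[p_0,p_1]$. To treat both theorems at once, we allow the law of the medium to depend on the level at which $\Lam_T$ is tested.

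Let $(\Pp^\lam)_{\lam\in\Rr}$ be laws on $E^{\Zz^d}$, each with independent and identically distributed coordinates. Let $h_T:\Gamma_*\to\Rr$, $T\geq2$, be Lipschitz functions with a common constant. We call the $h_T$ \emph{sharp thresholds} for $(\Pp^\lam)$ if, for every $\de\in(0,1]$ and every $N$, there is $C$ such that for all $T\geq2$, $q\in\Gamma_*$ and $\lam\in\Rr$
\begin{align}
\lam\geq h_T(q)+2\de\quad&\Longrightarrow\quad\Pp^\lam\big(\Lam_T(q,0)>\lam-\de\big)\leq C(\log T)^{-N},\label{thp}\\
\lam\leq h_T(q)-2\de\quad&\Longrightarrow\quad\Pp^\lam\big(\Lam_T(q,0)<\lam+\de\big)\leq C(\log T)^{-N}.\label{thm}
\end{align}
We write $\Pp_\theta$ for the Bernoulli product law with parameter $\theta$.

\begin{teo}\label{sharp}
For local coefficients, sharp thresholds exist in each of the following cases.
\begin{enumerate}
\item[(i)] $E=\Rr$, and every $\Pp^\lam$ is the standard Gaussian product law.
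\item[(ii)] $E=\{0,1\}$, $\sigma$ does not depend on $\omega$, $H$ is nondecreasing in $\omega$, and $\Pp^\lam=\Pp_{\vartheta(\lam)}$, where $\vartheta\in C^1(\Rr;(0,1))$ and $\vartheta'<0$.
\end{enumerate}
\end{teo}

\begin{teo}\label{conv}
If the coefficients are local and the $h_T$ are sharp thresholds, then $h_T(p_0)$ has a finite limit as $T\to\infty$.
\end{teo}

The main results follow from these statements.

\begin{proof}[Proof of Theorem \ref{main}.]
Consider local coefficients with Gaussian variables, and any $p_0$. By Theorems \ref{sharp}(i) and \ref{conv}, there are sharp thresholds and $h_T(p_0)$ converges. Since $\Pp^\lam$ does not depend on $\lam$, \eqref{thp}-\eqref{thm} show that this medium concentrates at $p_0$. By Lemma \ref{red} and approximation, the original medium concentrates at every slope. Proposition \ref{affine} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bern}.]
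Suppose first that the coefficients are local, and fix $p_0$. Set
\begin{align*}
\lam_+(\theta)&=\inf\{\lam:\ \Pp_\theta(\Lam_T(p_0,0)>\lam)\text{ is negligible}\},\\
\lam_-(\theta)&=\sup\{\lam:\ \Pp_\theta(\Lam_T(p_0,0)<\lam)\text{ is negligible}\}.
\end{align*}
These numbers are finite because $\Lam_T$ is bounded, see \eqref{bounds} below. We have $\lam_-\leq\lam_+$, and equality means concentration at $p_0$. We claim that
\begin{equation}\label{order}
\theta_1<\theta_2\quad\Longrightarrow\quad\lam_+(\theta_1)\leq\lam_-(\theta_2).
\end{equation}
If not, choose $\lam_-(\theta_2)<\lam_2<\lam_1<\lam_+(\theta_1)$, and choose $\vartheta$ as in Theorem \ref{sharp}(ii) with $\vartheta(\lam_i)=\theta_i$. By Theorem \ref{conv}, the corresponding thresholds $h_T(p_0)$ have a limit $h$. If $h<\lam_1$, then \eqref{thp} gives $\lam_+(\theta_1)\leq\lam_1$. Otherwise $h>\lam_2$, and \eqref{thm} gives $\lam_-(\theta_2)\geq\lam_2$. Both are contradictions.

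By \eqref{order}, the open intervals $(\lam_-(\theta),\lam_+(\theta))$ are pairwise disjoint, so at most countably many are nonempty. Discard these values of $\theta$ for each rational $p_0$ and each approximating medium from Lemma \ref{red}. For the remaining $\theta$, the original medium concentrates at all rational slopes, and Proposition \ref{affine} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pois}.]
Let $\iota$ be the intensity and let $k\geq1$ be an integer. Put $\omega_z=1$ if $\Pi$ meets $k^{-1}(z+[0,1)^d)$, and $\omega_z=0$ otherwise. These are independent Bernoulli variables with parameter $1-\exp(-\iota k^{-d})$. The set $\Pi_k=\{z/k:\omega_z=1\}$ is within Hausdorff distance $\sqrt d/k$ of $\Pi$. Thus the media built from $\Pi_k$ approximate the given one.

Rescale by $u\mapsto ku(\cdot/k,\cdot/k)$, and replace $\omega$ by $1-\omega$ if necessary. The $k$-th medium then satisfies the hypotheses of Theorem \ref{bern}. By the preceding proof, it concentrates at all rational slopes for $\iota$ outside a countable set. We take the union of these sets over $k$, pass to the limit, and apply Proposition \ref{affine}.
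\end{proof}

Section \ref{elem} contains the basic estimates and the proofs of Proposition \ref{affine} and Lemma \ref{red}. Theorem \ref{stab} is proved in Section \ref{adj}, Theorem \ref{sharp} in Section \ref{thr}, and Theorem \ref{conv} in Section \ref{ren}.

\section{Elementary estimates}\label{elem}

We use the standard comparison and stability theorems for viscosity solutions \cite{CIL}. If a solution satisfies $|Du|\leq L$, it remains a solution when $H$ is composed with the projection of $p$ onto $\{|p|\leq L\}$. So, when comparing Lipschitz solutions, we may assume that $H$ is globally Lipschitz.

\subsection{Lipschitz bounds and locality}

Bounds of the next type are well known, see for example \cite{AT}. We include the proof because its regularization is needed in Section \ref{adj}.

\begin{Lemma}\label{lip}
Given a uniform family and $B>0$, there is $L$ with the following property. If $\|Dg\|_\infty+\|D^2g\|_\infty\leq B$, then \eqref{hj} has a unique Lipschitz solution with initial data $g$, and $|u_t|,|Du|\leq L$.
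\end{Lemma}

\begin{proof}
Let $L\geq B$ be a number to be chosen. Compose $H$ with the projection onto $\{|p|\leq L+2\}$, and then mollify $H$, $\sigma$ and $g$ at scale $\nu\in(0,1)$. Replace $\sigma$ by the block matrix $(\sigma,\sqrt\nu I)$. We keep the same notation for the regularized data.

The equation is now uniformly parabolic and semilinear, with a globally Lipschitz nonlinearity. It has a smooth solution $u$ whose derivatives are bounded on bounded time intervals. Set
\[
\Ll f=f_t-\tr(AD^2f)+D_pH(x,Du)\cdot Df,\qquad w=\tfrac12|Du|^2.
\]
Since $\Ll u_t=0$, we have $|u_t|\leq\|u_t(\cdot,0)\|_\infty\leq M$, where $M$ is independent of $L$ and $\nu$. Differentiating the equation in $x$ gives
\[
\Ll w+|\sigma^\top D^2u|^2=2\sum_ku_{x_k}\tr\big(\sigma_{x_k}\sigma^\top D^2u\big)-D_xH\cdot Du.
\]
By Young's inequality,
\begin{equation}\label{bernstein}
\Ll w+\tfrac12|\sigma^\top D^2u|^2\leq C|Du|^2+|D_xH||Du|.
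\end{equation}
The equation and the Cauchy-Schwarz inequality also give
\begin{equation}\label{cs}
(u_t+H)^2\leq|\sigma|^2\,|\sigma^\top D^2u|^2.
\end{equation}

We claim that, for a suitable $L\geq M$ and all small $\nu$, we have $\Ll w\leq0$ wherever $L\leq|Du|\leq L+1$. In case (ii) of A\ref{a3}, \eqref{cs} yields $|\sigma^\top D^2u|^2\geq c|Du|^{2\gamma}$ at such points, if $L$ is large. The right-hand side of \eqref{bernstein} is at most $C|Du|^{\gamma+1}$ there. Both constants are independent of $L$, and $2\gamma>\gamma+1$, so the claim holds for large $L$. In case (i), choose $L$ so that the original Hamiltonian is at least $M+1$ for $|p|\geq L-1$. Then \eqref{cs} yields $|\sigma^\top D^2u|^2\geq1/(\nu d)$, and the claim holds for small $\nu$.

By \eqref{bernstein}, $\Ll w\leq C'(1+w)$ everywhere, with $C'$ depending on $L$. Hence, if $|Du|\leq L$ at some time, then $|Du|\leq L+1$ during a further interval of fixed length. On that interval the claim and the maximum principle give $|Du|\leq L$. By iteration this bound holds for all times.

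Finally, let $\nu\to0$. Compactness, stability and comparison show that the regularized solutions converge locally uniformly to the unique Lipschitz solution.
\end{proof}

\begin{Lemma}\label{loc}
Given a uniform family and $L>0$, there is $\kappa\geq1$ with the following property. Let $u,u'$ solve \eqref{hj} for two pairs of the family that coincide on $Q_{\kappa T}(x_0)$, with $|u_t|,|Du|,|u'_t|,|Du'|\leq L$. If $u(\cdot,0)\leq u'(\cdot,0)$ on $Q_{\kappa T}(x_0)$, then
\[
u(x_0,T)\leq u'(x_0,T)+4dL.
\]
\end{Lemma}

\begin{proof}
Let $\kappa=1+C_0^2+C_L$ and
\[
\psi(x,t)=2LT\sum_{i=1}^d\sum_{\pm}\exp\big(\pm(x-x_0)_i-\kappa T+(\kappa-1)t\big).
\]
Then $\psi_t-\tr(AD^2\psi)-C_L|D\psi|\geq0$. So $u'+\psi$ is a supersolution of the equation with $H$ truncated at $|p|=L$. On the lateral boundary of $Q_{\kappa T}(x_0)\times[0,T]$ we have $u-u'\leq2LT\leq\psi$. Comparison gives $u\leq u'+\psi$ in the cylinder, and $\psi(x_0,T)=4dLTe^{-T}\leq4dL$.
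\end{proof}

\begin{Corollary}\label{basic}
For $|q|,|q'|\leq B$ and $T'\geq T\geq1$,
\begin{gather}
\inf_yH(y,q)\leq\Lam_T(q,x)\leq\sup_yH(y,q),\qquad|\Lam_T(q,x)|\leq L,\label{bounds}\\
|\Lam_T(q,x)-\Lam_{T'}(q',x')|\leq C\Big(|q-q'|+\frac{|x-x'|+T'-T}{T}\Big).\label{modulus}
\end{gather}
\end{Corollary}

\begin{proof}
The first inequalities follow by comparison with affine functions of $(x,t)$. The function $u_q-q\cdot x$ solves the equation with Hamiltonian $H(x,q+\cdot)$ and zero data, so comparison also gives the dependence on $q$. The remaining bounds follow from Lemma \ref{lip}.
\end{proof}

For local coefficients, let $\tL_T(q,x)$ be the value of $\Lam_T(q,x)$ after all $\omega_z$ with $z\notin Q_{\kappa T+r}(x)$ have been replaced by $0$. It depends on finitely many variables. For $y\in\Zz^d$ it satisfies $\tL_T(q,y,\omega)=\tL_T(q,0,\tau_y\omega)$. By Lemma \ref{loc},
\begin{equation}\label{tilde}
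|\tL_T(q,x)-\Lam_T(q,x)|\leq\frac{C_1}T,\qquad C_1=4dL.
\end{equation}

\subsection{Reduction to affine data}

It is known that affine data determine homogenization, see \cite{DK}. In our setting the argument is short.

\begin{proof}[Proof of Proposition \ref{affine}.]
By Corollary \ref{basic}, $\overline H$ extends to a locally Lipschitz coercive function on $\Rr^d$. We first show that, almost surely, for all $q$ and $R$,
\begin{equation}\label{as}
\lim_{T\to\infty}\sup_{x\in Q_{RT}}|\Lam_T(q,x)-\overline H(q)|=0.
\end{equation}
Fix rational $q$, $R$ and $\de\in(0,1)$, and let $t_k=(1+\de)^k$. For large $k$, the cube $Q_{2Rt_k}$ has a $\de t_k$-net of integer points whose cardinality is bounded in $k$. The probability that $|\Lam_{t_k}(q,\cdot)-\overline H(q)|>\de$ somewhere on this net is $O(k^{-2})$. By the Borel-Cantelli lemma and \eqref{modulus}, the upper limit in \eqref{as} is almost surely at most $C\de$. This proves \eqref{as} for rational $q$, and \eqref{modulus} extends it to all $q$.

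Fix a realization satisfying \eqref{as}. We may assume that $Dg$ and $D^2g$ are bounded. By Lemma \ref{lip} and scaling, the $u^\ep$ with $\ep\leq1$ are uniformly Lipschitz. Let $\bar u$ be a locally uniform limit along a subsequence.

Suppose that a smooth function $\phi$ touches $\bar u$ from above at $(x_0,t_0)$, with $t_0>0$, and let $q=D\phi(x_0,t_0)$. For small $s>0$ and $x\in Q_{\kappa s}(x_0)$,
\[
u^\ep(x,t_0-s)\leq\bar u(x_0,t_0)-s\phi_t(x_0,t_0)+q\cdot(x-x_0)+Cs^2+o(1)
\]
as $\ep\to0$. Lemma \ref{loc}, applied after rescaling with $T=s/\ep$, gives
\[
u^\ep(x_0,t_0)\leq\bar u(x_0,t_0)-s\phi_t(x_0,t_0)-s\Lam_{s/\ep}(q,x_0/\ep)+Cs^2+o(1).
\]
Let $\ep\to0$, divide by $s$, and let $s\to0$. We obtain $\phi_t(x_0,t_0)+\overline H(q)\leq0$. The supersolution inequality is symmetric. Hence $\bar u$ is the unique Lipschitz solution of \eqref{eff}, and the whole family converges.
\end{proof}

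\subsection{Reduction to local coefficients}

\begin{proof}[Proof of Lemma \ref{red}.]
Let $f$ stand for $\sigma$ or for $H(\cdot,p,\cdot)$. Fix $o\in K$. Let $\omega^{y,r}$ agree with $\omega$ on $Q_r(y)$ and equal $o$ elsewhere. With $\chi(x)=\prod_i(1-|x_i|)_+$, define
\[
f^r(x,\omega)=\sum_{y\in\Zz^d}\chi(x-y)f(x,\omega^{y,r}).
\]
The translates of $\chi$ form a Lipschitz partition of unity. So these coefficients satisfy \eqref{stat} and A\ref{a2}-A\ref{a3}, with bounds independent of $r$. Their values at $x$ depend only on the sites in $Q_{r+1}(x)$.

By \eqref{stat} and uniform continuity on compact sets, $f^r\to f$ uniformly in $x$, $\omega$ and bounded $p$. Monotonicity in $\omega$ and independence of $\omega$ are both preserved. This proves the second assertion. It also allows us to assume, in proving the first, that $f$ has finite range.

Let $K$ be connected, and let $a_1,\dots,a_m$ be a maximal $\de$-separated subset. Partition $K$ into Borel sets $K_i$ by assigning each point to a nearest $a_i$. Then $K_i$ lies within distance $\de$ of $a_i$. It also contains a neighborhood of $a_i$, so $\mu(K_i)>0$. Join $a_i$ and $a_j$ when their distance is at most $2\de$. The closed balls of radius $\de$ about the $a_i$ cover the connected space $K$, so this graph is connected. Choose a finite walk that visits every vertex.

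Divide $\Rr$ into consecutive nondegenerate intervals, one for each position of the walk, so that the intervals attached to $a_i$ have total Gaussian measure $\mu(K_i)$. On each of them choose a Borel map into $K_i$ that sends the normalized Gaussian measure to the normalized restriction of $\mu$. Together these define a map $\Psi:\Rr\to K$ that sends the standard Gaussian law to $\mu$.

Let $\psi_i$ be the indicator of the union of the intervals attached to $a_i$, mollified at a scale smaller than the shortest interval. The $\psi_i$ are Lipschitz and nonnegative, and their sum is $1$. If $\psi_i(s)>0$, then $\Psi(s)$ is within distance $3\de$ of $a_i$. For $\xi\in\Rr^{\Zz^d}$ put
\[
f^\de(x,\xi)=\int_\Omega f(x,\omega)\,\pi_\xi(d\omega),\qquad\pi_\xi=\bigotimes_{z\in\Zz^d}\Big(\sum_i\psi_i(\xi_z)\,\delta_{a_i}\Big).
\]
Averaging preserves \eqref{stat} and the bounds in A\ref{a2}-A\ref{a3}. Moreover, $f^\de(x,\xi)$ is a polynomial with bounded coefficients in a bounded number of the $\psi_i(\xi_z)$. So the new coefficients are local.

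If the $\xi_z$ are independent standard Gaussian variables, then $\omega_z=\Psi(\xi_z)$ has law $\Pp$. Under this coupling, uniform continuity gives $f^\de(x,\xi)-f(x,\omega)\to0$ as $\de\to0$, uniformly in $x$, $\xi$ and bounded $p$.
\end{proof}

\section{Sensitivity by the adjoint method}\label{adj}

In this Section we prove Theorem \ref{stab}, in three steps, and deduce a bound on the total influence of the sites.

\paragraph{Step 1}
For $s\in[0,1]$ let
\[
\sigma^s=(1-s)\sigma^0+s\sigma^1,\qquad H^s=(1-s)H^0+sH^1.
\]
These pairs form a uniform family. Regularize them as in the proof of Lemma \ref{lip}, and let $u$ be the smooth solution with data $q\cdot x$. It depends smoothly on $s$, and $|Du|\leq L$ for small $\nu$. Let $\de$ be the sum of the two suprema in the statement, with $R=L+2$. The regularized coefficients satisfy $|\partial_s\sigma|+|\partial_sH|\leq\de$.

Fix $s$ and $x_0$. Let $\rho$ solve the adjoint problem
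\[
-\rho_t-\sum_{i,j}(A_{ij}\rho)_{x_ix_j}-\div\big(D_pH(x,Du)\rho\big)=0,\qquad\rho(\cdot,T)=\delta_{x_0}.
\]
This is the fundamental solution of a uniformly parabolic operator with smooth bounded coefficients. For $t<T$, $\rho(\cdot,t)$ is a probability density with Gaussian decay. Thus, for every smooth $f$ that is bounded together with its derivatives,
\begin{equation}\label{rep}
f(x_0,T)=\int_{\Rr^d}f(x,0)\rho(x,0)\,dx+\int_0^T\!\!\int_{\Rr^d}\rho\,\Ll f\,dx\,dt.
\end{equation}

\paragraph{Step 2}
Apply \eqref{rep} to $w=\frac12|Du|^2$ and use \eqref{bernstein}. Since $|Du|\leq L$ and $T\geq1$, we obtain
\begin{equation}\label{second}
\int_0^T\!\!\int_{\Rr^d}|\sigma^\top D^2u|^2\rho\,dx\,dt\leq CT,
\end{equation}
with $C$ independent of $\nu$, $s$ and $T$.

\paragraph{Step 3}
The derivative $\partial_su$ vanishes at $t=0$ and satisfies
\[
\Ll(\partial_su)=2\tr\big(\partial_s\sigma\,\sigma^\top D^2u\big)-\partial_sH(x,Du).
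\]
By \eqref{rep}, the Cauchy-Schwarz inequality and \eqref{second},
\[
|\partial_su(x_0,T)|\leq2\de\int_0^T\!\!\int_{\Rr^d}\big(1+|\sigma^\top D^2u|\big)\rho\,dx\,dt\leq C\de T.
\]
Integrate in $s$, let $\nu\to0$ and divide by $T$. This proves Theorem \ref{stab}. \qed

\begin{Corollary}\label{infl}
For local coefficients with $E=\Rr$, there is $b>0$ such that, for all $T\geq1$, $q\in\Gamma_*$ and $y\in\Zz^d$,
\[
\sum_{z\in\Zz^d}\Big|\frac{\partial\tL_T(q,y)}{\partial\omega_z}\Big|\leq b\qquad\text{almost everywhere.}
\]
\end{Corollary}

\begin{proof}
The function $\tL_T(q,y)$ depends on finitely many variables. By Theorem \ref{stab}, it is Lipschitz for the supremum norm, with a constant $b$ independent of $T$. It is therefore differentiable almost everywhere, and its gradient has $\ell^1$ norm at most $b$.
\end{proof}

\section{Sharp thresholds}\label{thr}

We now prove Theorem \ref{sharp}. For a function $G$ of Gaussian variables, $\partial_zG$ is the partial derivative in $\omega_z$. For Bernoulli variables, $\partial_zG=G|_{\omega_z=1}-G|_{\omega_z=0}$. The next Lemma is a form of Talagrand's inequality \cite{Tal}, and we follow the semigroup proof in \cite{CEL}.

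\begin{Lemma}\label{tal}
Let $G$ be a Lipschitz function of finitely many independent variables. Suppose that they are standard Gaussian, or Bernoulli with a parameter $\theta$ in a fixed compact subset of $(0,1)$. If $|\partial_zG|\leq b$ and $\Ee|\partial_zG|\leq b\beta$ for all $z$, with $0<\beta<1$, then
\[
\Var G\leq\frac{Cb}{\log(1/\beta)}\sum_z\Ee|\partial_zG|.
\]
\end{Lemma}

\begin{proof}
In the Gaussian case let $P_t$ be the Ornstein-Uhlenbeck semigroup. In the Bernoulli case let it be the semigroup that resamples each variable at rate one. Expansion in Hermite or Walsh polynomials gives
\[
\Var G=2\Var(\omega_0)\int_0^\infty e^{-2t}\sum_z\|P_t\partial_zG\|_2^2\,dt.
\]
Both semigroups are hypercontractive \cite{Gro}, \cite{DSC}: there is $c\in(0,1]$, uniform for $\theta$ in a compact set and independent of the number of variables, such that $\|P_tf\|_2\leq\|f\|_{k}$ for $k=1+e^{-2ct}$. Since $|\partial_zG|/b\leq1$ and $2/k-1=\tanh(ct)$,
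\[
\|\partial_zG\|_k^2\leq b^2\big(\Ee|\partial_zG|/b\big)^{2/k}\leq b\,\beta^{\tanh(ct)}\,\Ee|\partial_zG|.
\]
Finally, $e^{-2t}\leq e^{-2ct}$, and the substitution $s=\tanh(ct)$ gives
\[
\int_0^\infty e^{-2ct}\beta^{\tanh(ct)}\,dt=\frac1c\int_0^1\frac{\beta^s}{(1+s)^2}\,ds\leq\frac1{c\log(1/\beta)}.\qedhere
\]
\end{proof}

In the rest of this Section, $T\geq2$ and $q\in\Gamma_*$. We set $J=\lceil\sqrt T\rceil$ and $Y=\{0,\dots,J-1\}^d$, and we write $\tL(y)=\tL_T(q,y)$. By \eqref{modulus} and \eqref{tilde},
\begin{equation}\label{shift}
|\tL(y)-\Lam_T(q,0)|\leq CT^{-1/2}\qquad\text{for }y\in Y.
\end{equation}
Thus averaging over $Y$ hardly changes the value. As in \cite{BKS}, it makes each individual influence small.

\subsection{Gaussian variables}

\begin{proof}[Proof of Theorem \ref{sharp}(i).]
Let $F=J^{-d}\sum_{y\in Y}\tL(y)$. Corollary \ref{infl} gives $\sum_z|\partial_zF|\leq b$. By stationarity it also gives
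\[
\Ee|\partial_zF|\leq J^{-d}\sum_{y\in Y}\Ee|\partial_{z-y}\tL(0)|\leq bJ^{-d}.
\]
Let $a_0$ be a median of $F$. For $a\geq a_0$ and $\alpha>0$, put $G=\min\{(F-a)_+,\alpha\}$. Then $|\partial_zG|\leq|\partial_zF|\mathbf 1_{\{F>a\}}$ almost everywhere, and $\Pp(G=0)\geq\frac12$. Also $\Var G\geq\alpha^2\,\Pp(G=0)\,\Pp(G=\alpha)$. Lemma \ref{tal} with $\beta=J^{-d}$ therefore yields
\[
\frac{\alpha^2}2\,\Pp(F>a+\alpha)\leq\Var G\leq\frac{Cb^2}{\log T}\,\Pp(F>a).
\]
Take $\alpha$ to be a large constant times $(\log T)^{-1/2}$, so that $\Pp(F>a+\alpha)\leq\frac12\Pp(F>a)$. Iterating, and repeating the argument for $-F$, we get
\[
\Pp(|F-a_0|>\de)\leq Ce^{-c\de\sqrt{\log T}}\qquad\text{for all }\de>0.
\]
In particular $\Ee|F-a_0|\leq C(\log T)^{-1/2}$. Define $h_T(q)=\Ee\Lam_T(q,0)$. By \eqref{shift},
\[
\Pp\big(|\Lam_T(q,0)-h_T(q)|>\de\big)\leq Ce^{-c\de\sqrt{\log T}}.
\]
This implies \eqref{thp} and \eqref{thm}. The $h_T$ are uniformly Lipschitz by \eqref{modulus}.
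\end{proof}

\subsection{Bernoulli variables}

\begin{proof}[Proof of Theorem \ref{sharp}(ii).]
By comparison, $\tL(y)$ is nondecreasing in $\omega$. Let $S(s)=(1+e^{-s})^{-1}$. For $a\in\Rr$ define
\[
X_y=S\big(\sqrt T(\tL(y)-a)\big),\qquad G=J^{-d}\sum_{y\in Y}X_y,\qquad\Phi(\theta,a)=\Ee_\theta X_0=\Ee_\theta G.
\]
Differentiating the polynomial $\theta\mapsto\Phi(\theta,a)$ gives Russo's formula,
\[
I:=\partial_\theta\Phi=\sum_z\Ee_\theta\partial_zX_0=\sum_z\Ee_\theta\partial_zG.
\]
We have $0\leq\partial_zG\leq1$ and, by stationarity, $\Ee_\theta\part_zG\leq J^{-d}I$. If $I\leq J^{d/2}$, then Lemma \ref{tal} with $\beta=J^{-d/2}$ gives
\begin{equation}\label{varG}
\Var G\leq\frac{C}{\log T}\,\partial_\theta\Phi.
\end{equation}
If $I>J^{d/2}$, then \eqref{varG} holds because $\Var G\leq1$.

The functions $\log S$ and $\log(1-S)$ are $1$-Lipschitz. So \eqref{shift} implies $G(1-G)\leq CX_0(1-X_0)$. Since $S'=S(1-S)$, it follows that $\Ee_\theta[G(1-G)]\leq-CT^{-1/2}\partial_a\Phi$. Hence
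\begin{equation}\label{ode}
\Phi(1-\Phi)=\Var G+\Ee_\theta[G(1-G)]\leq\frac C{\log T}\big(\partial_\theta\Phi-\partial_a\Phi\big),
\end{equation}
uniformly for $\theta$ in compact subsets of $(0,1)$.

The function $\varphi(\lam)=\Phi(\vartheta(\lam),\lam)$ is strictly decreasing, and $\varphi(-L)\geq\frac12\geq\varphi(L)$. Define $h_T(q)\in[-L,L]$ by $\varphi(h_T(q))=\frac12$. Replacing $q$ by $q'$ changes $\tL$ by at most $C|q-q'|$. As $\Phi$ is nondecreasing in $\theta$ and $\vartheta$ is decreasing, it changes $h_T$ by at most the same amount.

By \eqref{ode},
\[
\frac d{d\lam}\log\frac{\varphi}{1-\varphi}\leq-c\log T\qquad\text{on }[-L-1,L+1].
\]
Let $\de\in(0,1]$, $\lam\geq h_T(q)+2\de$ and $\lam'=h_T(q)+\de/2$. For $T\geq2C_1/\de$, we deduce from \eqref{tilde} and monotonicity that
\[
\Pp_{\vartheta(\lam)}\big(\Lam_T(q,0)>\lam-\de\big)\leq\Pp_{\vartheta(\lam')}\big(\tL(0)\geq\lam'\big)\leq2\varphi(\lam')\leq2T^{-c\de/2}.
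\]
This proves \eqref{thp}. The proof of \eqref{thm} is the same, with $1-\varphi$ in place of $\varphi$.
\end{proof}

\section{Convergence of the thresholds}\label{ren}

Throughout this Section the coefficients are local and $\Gamma$ is a closed subsegment of $\Gamma_*$, possibly a single point. For a law $\Pp$ with independent and identically distributed coordinates, we set
\[
\eta_T(\Gamma,\lam)=\Pp\Big(\max_{q\in\Gamma,\;x\in Q_T}\Lam_T(q,x)>\lam\Big).
\]
We treat upper deviations. Every argument below has a counterpart for lower deviations, obtained by reversing the inequalities.

\subsection{Bending a plane across a bad box}

The following deterministic Lemma says that, if one slope of $\Gamma$ is good everywhere, then an isolated bad region has little effect on any slope of $\Gamma$.

\begin{Lemma}\label{bend}
Let $1\leq n\leq T$, $q^*\in\Gamma$, $x_0\in\Rr^d$, $C_2\geq1$ and $U=Q_{(\kappa+1)nT}$. Suppose that
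\begin{align}
\Lam_T(q^*,x)&\leq\lam&&\text{for all }x\in U,\label{good1}\\
\Lam_T(q,x)&\leq\lam&&\text{for all }q\in\Gamma\text{ and }x\in U\text{ with }|x-x_0|>C_2T.\label{good2}
\end{align}
Then
\[
\Lam_{nT}(q,x)\leq\lam+Cn^{-1/2}\qquad\text{for all }q\in\Gamma,\ x\in Q_{nT}.
\]
Here $\kappa$ depends only on the uniform family and $\Gamma_*$, and $C$ depends also on $C_2$.
\end{Lemma}

\begin{proof}
Fix a smooth $\zeta:\Rr\to\Rr$ with $\zeta(0)=0$ and $0\leq\zeta'\leq1$, such that $\zeta'=1$ on $[-1,1]$ and $\zeta'=0$ outside $[-2,2]$. Given $q\in\Gamma$, write $q^*-q=|q^*-q|e$ with $|e|=1$. Put $\ell=C_2T\sqrt n\geq1$ and
\[
\phi(x)=q\cdot x+|q^*-q|\,\ell\,\zeta\Big(\frac{e\cdot(x-x_0)}\ell\Big).
\]
Then $D\phi=q+\zeta'\,(q^*-q)$ belongs to $\Gamma$ everywhere, and $D\phi=q^*$ for $|x-x_0|\leq\ell$. Hence \eqref{good1}-\eqref{good2} give
\begin{equation}\label{allgood}
\Lam_T(D\phi(x),x)\leq\lam\qquad\text{for all }x\in U.
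\end{equation}
Moreover,
\begin{equation}\label{phi}
|\phi(x)-q\cdot x|\leq C\ell,\qquad|D^2\phi|\leq C/\ell,
\end{equation}
where $C$ depends only on $\Gamma_*$ and $\zeta$.

Let $v$ solve \eqref{hj} with initial data $\phi$. Lemma \ref{lip} gives a bound $L$, depending only on the family and $\Gamma_*$, that is valid for $v$ and for all $u_{q'}$ with $q'\in\Gamma_*$. We take $\kappa$ from Lemma \ref{loc} for this $L$. By \eqref{bounds}, we may assume $|\lam|\leq L$.

Let $x\in U$. On $Q_{\kappa T}(x)$, the function $\phi$ differs from its tangent plane at $x$ by at most $CT^2/\ell$. Lemma \ref{loc} and \eqref{allgood} give
\[
v(x,T)\geq\phi(x)-T\Lam_T(D\phi(x),x)-\frac{CT^2}\ell-4dL\geq\phi(x)-T\lam',
\]
where $\lam'=\lam+Cn^{-1/2}$. We claim that, for integers $0\leq k\leq n$,
\begin{equation}\label{iter}
v(x,kT)\geq\phi(x)-k(T\lam'+4dL)\qquad\text{for }x\in Q_{(\kappa+1)nT-k\kappa T}.
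\end{equation}
This is clear for $k=0$. To pass from $k$ to $k+1$, apply Lemma \ref{loc} to the solutions $v-k(T\lam'+4dL)$ and $v(\cdot,kT+\cdot)$, and then use the bound on $v(x,T)$.

Take $k=\lfloor n\rfloor$ in \eqref{iter}, and use $|v_t|\leq L$ on $[kT,nT]$. For $x\in Q_{nT}$ we get
\[
v(x,nT)\geq\phi(x)-nT\lam'-C(n+T).
\]
By \eqref{phi} and comparison, $u_q\geq v-C\ell$. Therefore
\[
\Lam_{nT}(q,x)\leq\lam'+C\,\frac{n+T+\ell}{nT}\leq\lam+Cn^{-1/2}.\qedhere
\]
\end{proof}

\begin{Proposition}\label{rec}
There is $C_3$, depending only on the local coefficients and $\Gamma_*$, such that for $1\leq n\leq T$, $q^*\in\Gamma$ and $\lam\in\Rr$
\[
\eta_{nT}\big(\Gamma,\lam+C_3n^{-1/2}\big)\leq C_3\,n^{2d}\,\eta_T(\Gamma,\lam)^2+C_3\,n^d\,\eta_T(\{q^*\},\lam).
\]
\end{Proposition}

\begin{proof}
Cover $U=Q_{(\kappa+1)nT}$ by at most $Cn^d$ cubes $Q_T(y)$ with $y\in\Zz^d$. By stationarity, \eqref{good1} fails with probability at most $Cn^d\eta_T(\{q^*\},\lam)$. Call a cube of the cover \emph{bad} if
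\[
\sup_{q\in\Gamma,\;x\in Q_T(y)}\tL_T(q,x)>\lam+C_1/T.
\]
By \eqref{tilde}, this event has probability at most $\eta_T(\Gamma,\lam)$. It depends only on the sites within distance $C'T$ of $y$, for a constant $C'$. By independence, the probability of finding two bad cubes with centers more than $2C'T$ apart is at most $Cn^{2d}\eta_T(\Gamma,\lam)^2$.

Outside these two events, all bad cubes lie in one ball of radius $C_2T$, with $C_2=2C'+\sqrt d$. By \eqref{tilde}, conditions \eqref{good1}-\eqref{good2} then hold with $\lam+2C_1/T$ in place of $\lam$. Since $1/T\leq n^{-1/2}$, Lemma \ref{bend} gives the result.
\end{proof}

\subsection{The thresholds drift only where they are flat}

Let the $h_T$ be sharp thresholds for $(\Pp^\lam)$. We write $\eta^\lam_T$ for $\eta_T$ computed under $\Pp^\lam$.

\begin{Lemma}\label{dict}
Let $\de\in(0,1]$ and $N\geq1$. For $T$ large, uniformly in $\Gamma$ and $\lam$, the following hold.
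\begin{enumerate}
\item[(a)] If $\max_\Gamma h_T+2\de\leq\lam$, then $\eta_T^\lam(\Gamma,\lam)\leq(\log T)^{-N}$.
\item[(b)] If $\eta^\lam_T(\Gamma,\lam+\de/2)\leq\frac12$, then $\max_\Gamma h_T<\lam+2\de$.
\item[(c)] $\inf_{x,\omega}H(x,q,\omega)-\de\leq h_T(q)\leq\sup_{x,\omega}H(x,q,\omega)+\de$ for $q\in\Gamma_*$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For large $T$, \eqref{modulus} provides a finite subset of $\Gamma\times\Zz^d$, with cardinality bounded in terms of $\de$, such that every value of $\Lam_T$ on $\Gamma\times Q_T$ is within $\de$ of a value on this subset. So (a) follows from stationarity and \eqref{thp}, used with exponent $N+1$.

If $h_T(q)\geq\lam+2\de$ for some $q\in\Gamma$, then \eqref{thm} shows that $\Lam_T(q,0)\geq\lam+\de$ with $\Pp^\lam$-probability greater than $\frac12$. This gives (b).

Finally, take $\lam=h_T(q)\pm2\de$ in \eqref{thp}-\eqref{thm}. We find that $\Lam_T(q,0)\leq h_T(q)+\de$ for some $\omega$, and that $\Lam_T(q,0)\geq h_T(q)-\de$ for some $\omega$. Then (c) follows from \eqref{bounds}.
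\end{proof}

We use the scales $T_j=(j!)^4$. The ratio $n_j=T_{j+1}/T_j$ equals $(j+1)^4$, so $\sum_jn_j^{-1/2}<\infty$. For large $j$ we have $n_j\leq T_j$ and $\log T_j\geq j$. Given $\Gamma$, set
\[
M_j=\max_\Gamma h_{T_j},\qquad m_j=\min_\Gamma h_{T_j}.
\]
These sequences are bounded, by Lemma \ref{dict}(c).

\begin{Proposition}\label{nodrift}
For every $\de\in(0,1]$ there is $j_0$ with the following property. If $j_0\leq i<j$ and $M_k-m_k>4\de$ for all $k$ with $i<k<j$, then
\[
M_j\leq M_i+4\de\qquad\text{and}\qquad m_j\geq m_i-4\de.
\]
\end{Proposition}

\begin{proof}
We prove the first inequality. The second follows in the same way from lower deviations. Let
\[
\lam=M_i+2\de,\qquad\lam_k=\lam+C_3\sum_{l=i}^{k-1}n_l^{-1/2}.
\]
If $j_0$ is large, then $\lam\leq\lam_k\leq\lam+\de/2$ for all $k\geq i$. We show by induction that
\begin{equation}\label{ind}
\eta^\lam_{T_k}(\Gamma,\lam_k)\leq k^{-9d}\qquad\text{for }i\leq k\leq j.
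\end{equation}
The law $\Pp^\lam$ stays fixed during the induction. The case $k=i$ is Lemma \ref{dict}(a).

Assume \eqref{ind} for some $k<j$. We first check that $m_k\leq M_i$. This is obvious if $k=i$. If $k>i$, then Lemma \ref{dict}(b) gives $M_k<M_i+4\de$, and hence $m_k<M_k-4\de<M_i$.

So there is $q^*\in\Gamma$ with $h_{T_k}(q^*)+2\de\leq\lam$. By Lemma \ref{dict}(a),
\[
\eta^\lam_{T_k}(\{q^*\},\lam_k)\leq\eta^\lam_{T_k}(\{q^*\},\lam)\leq k^{-14d}.
\]
Proposition \ref{rec} now gives
\[
\eta^\lam_{T_{k+1}}(\Gamma,\lam_{k+1})\leq C_3(k+1)^{8d}k^{-18d}+C_3(k+1)^{4d}k^{-14d}\leq(k+1)^{-9d},
\]
provided $j_0$ is large. This proves \eqref{ind}. Taking $k=j$ and applying Lemma \ref{dict}(b), we get $M_j<\lam+2\de=M_i+4\de$.
\end{proof}

\begin{Corollary}\label{dich}
For every $\Gamma$, either $M_j-m_j\to0$, or both $M_j$ and $m_j$ converge.
\end{Corollary}

\begin{proof}
Suppose that $\liminf(M_j-m_j)>0$. For every small $\de$, Proposition \ref{nodrift} applies to all large $i<j$. Hence $\limsup M_j\leq\liminf M_j+4\de$, and so $M_j$ converges. The same reasoning applies to $m_j$.

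Suppose instead that $\liminf(M_j-m_j)=0$, and fix $\de\in(0,1]$. For large $j$, let $i$ be the last index smaller than $j$ with $M_i-m_i\leq4\de$. Then $i\geq j_0$, and Proposition \ref{nodrift} gives $M_j-m_j\leq12\de$. Thus $M_j-m_j\to0$.
\end{proof}

Coercivity rules out the first alternative on $\Gamma_*$, and this is enough to conclude.

\begin{proof}[Proof of Theorem \ref{conv}.]
For $s\in[0,1]$ let $\Gamma_s=[p_0,p_0+s(p_1-p_0)]$. By Corollary \ref{dich}, the limit
\[
f(s)=\lim_{j\to\infty}\Big(\max_{\Gamma_s}h_{T_j}-\min_{\Gamma_s}h_{T_j}\Big)
\]
exists. It is continuous in $s$, because the $h_T$ are uniformly Lipschitz. We have $f(0)=0$, and $f(1)\geq1$ by \eqref{gap} and Lemma \ref{dict}(c).

Given $\de\in(0,1)$, choose $s$ with $f(s)=\de$. For $\Gamma_s$, the sequences $M_j$ and $m_j$ then converge, and their limits differ by $\de$. Since $m_j\leq h_{T_j}(p_0)\leq M_j$,
\[
\limsup_{j\to\infty}h_{T_j}(p_0)-\liminf_{j\to\infty}h_{T_j}(p_0)\leq\de.
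\]
As $\de$ is arbitrary, $h_{T_j}(p_0)$ converges to a finite number $h$.

It remains to treat the intermediate scales. Let $T_{j+1}\leq T\leq T_{j+2}$ and $n=T/T_j$. For large $j$ we have $j^4\leq n\leq(j+2)^8\leq T_j$. Put $\lam=h_{T_j}(p_0)+2\de$. Lemma \ref{dict}(a) gives $\eta^\lam_{T_j}(\{p_0\},\lam)\leq j^{-9d}$. Then Proposition \ref{rec}, with $\Gamma=\{p_0\}$, gives
\[
\eta^\lam_T\big(\{p_0\},\lam+C_3j^{-2}\big)\leq Cj^{-d}.
\]
For large $j$, Lemma \ref{dict}(b) yields $h_T(p_0)<h_{T_j}(p_0)+4\de$. Lower deviations yield $h_T(p_0)>h_{T_j}(p_0)-4\de$. Therefore $h_T(p_0)\to h$ as $T\to\infty$.
\end{proof}

\end{document}
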